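\documentclass[10pt, a4paper, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nm}{Nm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
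\newcommand{\fl}[1]{\lfloor #1 \rfloor}

\title[The Integers in Complex Function Fields]
{The Integers are Diophantine in Complex Function Fields of Several Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\setcounter{tocdepth}{1}

\begin{abstract}
We show that $\ZZ$ is a Diophantine subset of $\CC(t_1,t_2)$, and more
generally of the function field of every complex variety of dimension at
least two. As an application of the method, we construct a smooth projective
family over an open subset of the affine line over $\QQ$ whose fibres over
all rational points are geometrically rational, whereas its very general
fibre is not stably rational. The first result strengthens work of
Kim--Roush~\cite{KR92} and Eisentr\"ager~\cite{Ei04}.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a field. A subset of $K^r$ is called \emph{Diophantine} if it is a
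coordinate projection of the set of solutions in $K$ of a finite system of
polynomial equations with coefficients in $K$. A basic question about a field
of characteristic zero is whether its subring $\ZZ$ is Diophantine. If so,
the negative solution of Hilbert's tenth problem~\cite{Ma70} carries over to
$K$, together with a Diophantine description of all listable sets of integers.

Denef~\cite{De78} proved that $\ZZ$ is Diophantine in $\RR(t)$. He obtains the
integer $n$ as the value at a place of a function attached to the $n$-th
multiple of a point on an elliptic curve. This requires Diophantine control of
a valuation. Such control is available over real and $p$-adic constant
fields~\cite{De78,KR95,MB05} and, by the work of Becher, Daans and
Dittmann~\cite{BDD23}, over global fields and many large fields. None of these
results covers function fields of complex varieties. For $\CC(t_1,t_2)$, Kim
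and Roush~\cite{KR92} proved undecidability by constructing a Diophantine
\emph{model} of arithmetic, in which integers are represented by points on
elliptic curves, and Eisentr\"ager~\cite{Ei04} extended this to all complex
function fields of transcendence degree at least two. Such a model does not
connect the point that represents $n$ with the element $n$ of the field. To our
knowledge, it has remained open for each of these fields whether $\ZZ$ itself
is Diophantine. We settle this question:

\begin{theorem}[Proposition~\ref{Prop.Z}, Corollary~\ref{Cor.Listable}]
\label{Thm.A}
Let $K$ be a finitely generated extension of $\CC$ of transcendence degree at
least two. Then $\ZZ$ is Diophantine in $K$. Moreover, a subset of $\QQ^r$ is
Diophantine in $K$ if and only if it is listable.
\end{theorem}

Our definition of $\ZZ$ rests on the fact that $a\zeta(z)-\zeta(nz)$ is an
elliptic function exactly when $a=n$, where $\zeta$ is the Weierstrass zeta
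function of an elliptic curve $E$. By the addition formula, this function
solves a functional equation on $E\times E$ with algebraic right-hand side. We
cannot express that the unknown functions in this equation depend on one
variable only. Instead we ask them to be norms from certain cubic extensions,
which for functions of one variable holds by Tsen's theorem. This way of
testing algebraic dependence goes back to~\cite{KR92}; see also
Pop~\cite{Po02}. The main point is that the weakened equation still forces
$a$ to be an integer. To see this, we choose a valuation on $\CC$ for which $E$
is a Tate curve and recover $a$ as a winding number on the skeleton of
$E\times E$ (Proposition~\ref{Prop.Key}).

\medskip

The same system of equations has a consequence in birational geometry. In a
smooth projective family of complex varieties, the rational fibres and the
stably rational fibres are each parametrized by a countable union of closed
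subsets~\cite{KT19,NS19}, and this union can be dense without being the whole
base~\cite{HPT18}. Suppose that the family is defined over an open subset of
$\AA^1_\QQ$ and that its very general fibre is irrational. One may hope to find
a geometrically irrational fibre over a rational point, just as one finds a
rational point where the Picard number does not jump~\cite{An96}. This is not
always possible:

\begin{theorem}[Corollary~\ref{Cor.Family}]
\label{Thm.B}
There exist a dense open subset $U\subseteq\AA^1_\QQ$ and a smooth projective
morphism $\cY\to U$ with geometrically integral fibres such that the following
holds for the complex variety $\cY_b$, where $b\in U(\CC)$:
\begin{enumerate}
\item If $b$ is a rational number, then $\cY_b$ is rational.
\item If $b$ is transcendental, then $\cY_b$ is not stably rational.
\end{enumerate}
\end{theorem}

\subsection*{Algebraic constants?}
The equations in Theorem~\ref{Thm.A} involve two transcendental constants, and
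the proof does not apply to $\Qbar(t_1,t_2)$. It also says nothing about
$\CC(t)$. Bogomolov, B\"ohning and Graf von Bothmer~\cite[Question~4.2]{BBB16}
ask whether a family over $\Qbar$ is birationally isotrivial as soon as its
fibres over all algebraic points are birational to each other.
Theorem~\ref{Thm.B} shows that rational points do not suffice, but we do not
answer their question.

\section{Preliminaries}

In this section we fix the notation and prove two elementary lemmas.

Diophantine sets are stable under finite unions, finite intersections and
projections. In particular, if $Z\to\AA^r_K$ is a morphism of $K$-schemes of
finite type, then the image of $Z(K)$ is Diophantine.

For a real valuation $\val$ we write $|f|=\exp(-\val f)$, and we denote by
$\bar f$ the residue of an element with $|f|\leq1$. We write $f\sim g$ if
$|f-g|<|g|$. For an element $y$ of a ring, the norm form of the extension by a
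cube root of $y$ is
\[
 \Nm_y(w_0,w_1,w_2)=w_0^3+yw_1^3+y^2w_2^3-3yw_0w_1w_2\,.
\]
We will use the following variant of the Mason--Stothers inequality.

\begin{lemma}
\label{Lem.Hurwitz}
Let $\kappa$ be an algebraically closed field of characteristic $\neq3$, let
$\rho\colon\PP^1_\kappa\to\PP^1_\kappa$ be non-constant, and let
$C\subseteq\PP^1(\kappa)$ consist of three points. Then at some point of
$\rho^{-1}(C)\setminus\{0,\infty\}$ the multiplicity of $\rho$ is not divisible
by $3$.
\end{lemma}

\begin{proof}
After removing a power of the Frobenius morphism, we may assume that $\rho$ is
separable, say of degree $d$. By the Riemann--Hurwitz formula, $\rho^{-1}(C)$
has at least $d+2$ points. Let $j\leq2$ be the number of those that lie in
$\{0,\infty\}$. If the statement were false, there would be at most
$j+(3d-j)/3<d+2$ points.
\end{proof}

Let $k$ be a field of characteristic zero and let $\varepsilon\in k$ satisfy
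$\varepsilon(4+27\varepsilon)\neq0$. Throughout, $E$ denotes the elliptic curve
\[
 y^2=x^3+x^2+\varepsilon\,,\qquad
 j(E)=\frac{-256}{\varepsilon(4+27\varepsilon)}\,,
\]
and the slope of the chord through two of its affine points is denoted by
\[
 \mu(P_1,P_2)=\frac{y(P_1)-y(P_2)}{x(P_1)-x(P_2)}\,.
\]

\begin{definition}
A \emph{Tate embedding} is an embedding of $k$ into an algebraically closed
complete valued field $\Omega$ such that $\val(\Omega^\ast)=\QQ$,
$\val(\varepsilon)=1$, and the residue field $\kappa$ of $\Omega$ has
characteristic $\neq2,3$.
\end{definition}

Fix a Tate embedding. By Tate's theorem~\cite{Ta95} there exists $q\in\Omega$
with $\val q=1$ such that, for every complete valued extension $F$ of $\Omega$,
we have a group isomorphism $F^\ast/q^\ZZ\to E(F)$. It is given by
$x=4\alpha^2X(z)+\beta$ and $y=4\alpha^3Y(z)$, where
\[
 X(z)=\sum_{i\in\ZZ}\frac{q^iz}{(1-q^iz)^2}\,,\qquad
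 Y(z)=\sum_{i\in\ZZ}\frac{q^iz(1+q^iz)}{(1-q^iz)^3}\,,
\]
and where $\alpha,\beta\in\Omega$ satisfy $\bar\alpha=1$ and $\bar\beta=0$.
Indeed, after completing the square and rescaling, Tate's equation reads
$y^2=x^3+x^2+16a_4(q)x+64a_6(q)$. It has the same reduction as the equation of
$E$, and $c_4$, $c_6$ are units. Hence an isomorphism between the two curves is
congruent to the identity, up to the sign of $y$. For $P\in E(F)$ with
parameter $z$ we put
\[
 \trop(P)=\val z\in\RR/\ZZ\,.
\]

\begin{lemma} $ $
\label{Lem.Tate}
\begin{enumerate}
\item\label{Lem.Tate1} If $P\in E(F)$ has parameter $z$ with
$\val z\notin\frac12\ZZ$, then $|x(P)|<1$ and $y(P)\sim cz^{\pm1}$ for some
$c\in\Omega^\ast$.
\item\label{Lem.Tate2} Let $P_1+P_2+P_3=0$ in $E(F)$, and assume that the
$\trop(P_i)$ are non-zero and pairwise distinct. If $T_1,T_2\in\RR$ represent
$\trop(P_1),\trop(P_2)$, then $|\mu(P_1,P_2)|=1$ and
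\[
 \overline{\mu(P_1,P_2)}=1-2\bigl(\fl{T_1+T_2}-\fl{T_1}-\fl{T_2}\bigr)\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $0<\val z<1$, then $X(z)$ and $Y(z)$ have valuation at least
$\min(\val z,1-\val z)$. If moreover $\val z<\frac12$, then
$X(z)\sim Y(z)\sim z$. As $Y(q/z)=-Y(z)$, this gives~\eqref{Lem.Tate1}.

\eqref{Lem.Tate2}: The right-hand side does not depend on the representatives,
so we represent $\trop(P_i)$ by $T_i\in(0,1)$ for $i=1,2,3$. We have to show
that the slope of the line through $P_1,P_2,P_3$ has residue $1$ if
$T_1+T_2+T_3=1$, and residue $-1$ if $T_1+T_2+T_3=2$. Negating the three points
exchanges the two cases and changes the sign of the slope. So we may assume that
the sum is $1$ and, after renumbering, that $T_1$ is the smallest term. Then
$T_1<\frac12$ and $T_1<\min(T_2,1-T_2)$. For parameters $z_i$ with
$\val z_i=T_i$, both $X(z_1)-X(z_2)$ and $Y(z_1)-Y(z_2)$ are therefore
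$\sim z_1$, and the slope is $\sim\alpha\sim1$.
\end{proof}

\section{A system of equations attached to the zeta function}
\label{Sec.System}

The goal of this section is to write down the system of equations behind both
theorems and to solve it for suitable rational values of its parameter, see
Proposition~\ref{Prop.Existence}.

\medskip

Let $L=k(E\times E)$ and let $u=(u_1,u_2)\in E(L)^2$ be the generic point. Let
$\sigma_i$ be the automorphism of $L$ that changes the sign of $u_i$ and fixes
the other point, and let $\pi$ be the one that exchanges $u_1$ and $u_2$. They
generate a group $G$ of order $8$ with fixed field
\[
 K_0=k(s_1,s_2)\,,\qquad s_1=x(u_1)+x(u_2)\,,\quad s_2=x(u_1)x(u_2)\,.
\]
For $\ell=(i,j)\in\ZZ^2$ and a pair $P=(P_1,P_2)$ of elements of an abelian
group we write $\ell(P)=iP_1+jP_2$. Let
\[
 \Lambda=\{(1,0),\ (0,1),\ (1,1),\ (1,-1)\}\,.
\]
These vectors span the four lines of $(\ZZ/3\ZZ)^2$. When they are used as
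indices, we abbreviate them by $1$, $2$, $+$, $-$. Finally, we fix a positive
multiple $N$ of $3$.

\begin{definition}
\label{Def.System}
Let $A$ be a $K_0$-algebra, let $a\in A$, and let $G$ act on
$R=A\otimes_{K_0}L$ through the second factor. We denote by $\cZ_a(A)$ the set
of all tuples
\[
 D,D'\in E(R)^2\,,\qquad h_\ell\in R\,,\qquad w_{\ell,c}\in R^3
 \qquad(\ell\in\Lambda,\ c\in\{0,1\})
\]
that satisfy the following conditions, where $P=u+ND$ and $P'=u+ND'$:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The points $P_i$, $P_i'$ lie in the affine part of $E$, and
$x(P_1)-x(P_2)$, $x(P_1')-x(P_2')$ are units of $R$.
\item\label{S2} $\sigma_1h_1=-h_1$, $\ \sigma_2h_1=h_1$ and $\pi h_1=h_2$.
\item\label{S3} $h_\pm=h_1\pm h_2+a\,\mu(P_1',\pm P_2')-\mu(P_1,\pm P_2)$ for
both signs.
\item\label{S4} $h_\ell-c=\Nm_{y(\ell(u))}(w_{\ell,c})$ for all
$\ell\in\Lambda$ and $c\in\{0,1\}$.
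\end{enumerate}
We denote by $\cZ^0_a(A)\subseteq\cZ_a(A)$ the subset where $D'=0$.
\end{definition}

These are locally closed conditions on the product of $\AA^1_{K_0}$ with the
Weil restriction of $E^4\times\AA^{28}$ from $L$ to $K_0$. Hence $\cZ_a$ and
$\cZ_a^0$ are the fibres over $a$ of schemes $\cZ$ and $\cZ^0$ of finite type
over $\AA^1_{K_0}$. Their formation commutes with extensions of $k$.

\begin{proposition}
\label{Prop.Existence}
Let $k=\CC$, let $m,n$ be integers with $m\equiv n\equiv1 \pmod N$, and let
$a=n/m$. Then $\cZ_a(K_0)\neq\varnothing$. If $m=1$, then
$\cZ^0_a(K_0)\neq\varnothing$.
\end{proposition}

\begin{proof}
Uniformize $E(\CC)$ by $x=\wp-\frac13$ and $y=\frac12\wp'$. The addition
formula for the Weierstrass zeta function reads
\[
 \zeta(z+z')-\zeta(z)-\zeta(z')=\mu(z,z')\,.
\]
The odd function $g(z)=a\zeta(mz)-\zeta(nz)$ is elliptic, as its quasi-periods
are $am-n=0$ times those of $\zeta$. Put $D=\frac{n-1}{N}u$,
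$D'=\frac{m-1}{N}u$ and $h_\ell=g(\ell(u))$. Then $P=nu$ and $P'=mu$, and
\ref{S1}, \ref{S2}, \ref{S3} hold.

By Tsen's theorem, the cubic form $\Nm_y(w_0,w_1,w_2)-(g-c)w_3^3$ has a
non-trivial zero over $\CC(E)$. Since $y$ has simple zeros, it is not a cube,
and so $w_3\neq0$. Thus $g-c$ is a value of $\Nm_y$ over $\CC(E)$. Pulling back
by $\ell\colon E\times E\to E$, we get~\ref{S4}.
\end{proof}

\section{Solutions along the skeleton of a product of Tate curves}
\label{Sec.Skeleton}

In this section we fix a Tate embedding $k\subseteq\Omega$ and prove a converse
to Proposition~\ref{Prop.Existence}. It concerns solutions in a Banach algebra,
into which we will later embed various function fields.

\medskip

For $r\in\RR^2$, let $F_r$ be the completion of $\Omega(z_1,z_2)$ for the Gauss
valuation
\[
 \val_r\Bigl(\sum_{\nu\in\ZZ^2}c_\nu z^\nu\Bigr)
 =\min_\nu\,\bigl(\val c_\nu+\nu(r)\bigr)\,,
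\]
and let $|\cdot|_r$ be its absolute value. The same formula computes $\val_r$
of a non-zero Laurent series that converges on all of $(\Omega^\ast)^2$. The
result is a concave real function of $r$, and hence it is continuous. By Tate
uniformization, every element of $\Omega(E\times E)$ is a quotient of such
series. We obtain embeddings $\Omega(E\times E)\to F_r$ under which $u_i$ has
parameter $z_i$, and $r\mapsto|f|_r$ is continuous for every
$f\in\Omega(E\times E)$. This function is $\ZZ^2$-periodic, since $f$ is
invariant under $z_i\mapsto qz_i$.

Let $\cA$ be the completion of $\Omega(E\times E)$ for the norm
$\|f\|=\max_r|f|_r$. This is a Banach $\Omega$-algebra with a homomorphism
$\cA\to F_r$ for every $r$. It has the following properties:
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} For $f\in\cA$, the function $r\mapsto|f|_r$ is continuous and
$\ZZ^2$-periodic, being a uniform limit of such functions.
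\item\label{A2} The group $G$ acts on $\cA$, and $|gf|_r=|f|_{gr}$ for
$g\in\{\sigma_1,\sigma_2,\pi\}$. Here $\sigma_i$ changes the sign of $r_i$ and
$\pi$ exchanges $r_1$ and $r_2$.
\item\label{A3} The closed subalgebra $\cA^G$ contains $\Omega(s_1,s_2)$, and
$\|s_1\|,\|s_2\|\leq1$ by Lemma~\ref{Lem.Tate}\eqref{Lem.Tate1} and continuity.
\item\label{A4} For $P\in E(\cA)$, let $\trop_P(r)$ be the value of $\trop$ at
the image of $P$ in $E(F_r)$. Then $\trop_P\colon\RR^2\to\RR/\ZZ$ is continuous
and $\ZZ^2$-periodic.
\end{enumerate}
To see~\ref{A4}, note that by~\ref{A1} the seminorms $|\cdot|_r$ define a
continuous map from $\RR^2/\ZZ^2$ to the Berkovich spectrum of $\cA$. The point
$P$ maps this spectrum continuously to
$E^{\mathrm{an}}=\mathbb{G}_m^{\mathrm{an}}/q^\ZZ$, and
$\val z\bmod\ZZ$ is continuous on the latter, see~\cite{Be90}.

\begin{proposition}
\label{Prop.Key}
Let $a\in k$ with $|a|\leq1$. If $\cZ_a(\cA^G)\neq\varnothing$, then there are
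integers $m\equiv n\equiv1\pmod N$ such that $|am-n|<1$. If
$\cZ^0_a(\cA^G)\neq\varnothing$, then one can take $m=1$.
\end{proposition}

For the proof we work on the connected set $S=\RR^2\setminus\QQ^2$. Let
$r\in S$. The value group of $F_r$ is $\Gamma_r=\QQ+\ZZ r_1+\ZZ r_2$, and
$M_r=\{\nu\in\ZZ^2\mid\nu(r)\in\QQ\}$ is a saturated subgroup of $\ZZ^2$ of
rank at most one. If $M_r=0$, we call $r$ \emph{generic}. In this case the
residue field of $F_r$ is $\kappa$. Otherwise it is $\kappa(\tau)$, where
$\tau$ is the residue of a monomial $cz^\nu$ with $c\in\Omega^\ast$ and
$M_r=\ZZ\nu$.

For $\ell\in\ZZ^2$ we call $r$ \emph{$\ell$-regular} if
$\ell(r)\notin3\Gamma_r$. Note that $\QQ\subseteq3\Gamma_r$ and that
$\Gamma_r/3\Gamma_r=\ZZ^2/(M_r+3\ZZ^2)$. Hence a generic point is
$\ell$-regular for all $\ell\notin3\ZZ^2$, and
\begin{equation}
\label{Eq.Three}
 \text{every $r\in S$ is $\ell$-regular for at least three of the four
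 $\ell\in\Lambda$.}
\end{equation}

\begin{lemma}
\label{Lem.Norm}
Let $r\in S$ be non-generic, $\ell$-regular and $\ell'$-regular, where
$\ell,\ell'\in\Lambda$. Let $f$ and $f'$ be non-zero values over $F_r$ of
$\Nm_{y(\ell(u))}$ and $\Nm_{y(\ell'(u))}$, respectively.
\begin{enumerate}
\item\label{Lem.Norm1} If $|f|_r=1$, then $\bar f$ is a cube in $\kappa(\tau)$.
\item\label{Lem.Norm2} If $|f|_r=|f'|_r$, then $\overline{f/f'}$ is a power of
$\tau$ times a cube.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y=y(\ell(u))$. By Lemma~\ref{Lem.Tate}\eqref{Lem.Tate1} we have
$y\sim cz^{\pm\ell}$, so $\val_ry\notin3\Gamma_r$. Write
$f=\Nm_y(w_0,w_1,w_2)$. The non-zero terms among $w_0^3$, $yw_1^3$, $y^2w_2^3$
have pairwise distinct valuations, and the valuation of $yw_0w_1w_2$ is the
mean of the valuations of these three terms. Hence $f\sim y^iw_i^3$ for some
$i\in\{0,1,2\}$. If $|f|_r=1$, then $i=0$, which gives~\eqref{Lem.Norm1}.

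Every element of $F_r^\ast$ is the product of a monomial $cz^\nu$ and an
element of absolute value $1$. Thus $f/f'\sim cz^\nu w^3$ for some
$c\in\Omega^\ast$, $\nu\in\ZZ^2$ and $w$ with $|w|_r=1$. If $|f|_r=|f'|_r$,
then $\nu\in M_r$ and the residue of $cz^\nu$ lies in $\kappa^\ast\tau^\ZZ$.
This gives~\eqref{Lem.Norm2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop.Key}]
We apply the $G$-equivariant homomorphism $\cA^G\otimes_{K_0}L\to\cA$ to a
solution. This yields $D,D'\in E(\cA)^2$ and elements $h_\ell$, $w_{\ell,c}$
over $\cA$ that satisfy \ref{S1}--\ref{S4}. As $3$ divides $N$, both
$\trop_{\ell(P)}(r)$ and $\trop_{\ell(P')}(r)$ are represented by elements of
$\ell(r)+3\Gamma_r$. Therefore, for all $\ell\in\ZZ^2$,
\begin{equation}
\label{Eq.Nonzero}
 \trop_{\ell(P)}(r)\neq0\quad\text{and}\quad\trop_{\ell(P')}(r)\neq0
 \qquad\text{if $r$ is $\ell$-regular.}
\end{equation}
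In particular, Lemma~\ref{Lem.Tate}\eqref{Lem.Tate2} applies at every generic
$r$ to the four slopes in~\ref{S3}. As generic points are dense, these slopes
have norm $1$. With $h=(h_1,h_2)$ we get
\begin{equation}
\label{Eq.Linear}
 \|h_\ell-\ell(h)\|\leq1\qquad\text{for all $\ell\in\Lambda$.}
\end{equation}
We put $|h|_r=\max(|h_1|_r,|h_2|_r)$.

\begin{claim}
\label{Claim.Constant}
Let $\ell\in\Lambda$. If $r\in S$ is $\ell$-regular and $|h|_r\leq1$, then
there is $c\in\Omega$ with $|c|\leq1$ such that $|h_\ell-c|_{r'}<1$ for all
$r'$ near $r$.
\end{claim}

\begin{proof}
By~\eqref{Eq.Linear} we have $|h_\ell|_r\leq1$. In view of~\ref{A1}, it is
enough to show that the residue $H$ of $h_\ell$ at $r$ lies in $\kappa$. If
not, then $r$ is non-generic, and $H$ and $H-1$ are cubes in $\kappa(\tau)$
by~\ref{S4} and Lemma~\ref{Lem.Norm}\eqref{Lem.Norm1}. This contradicts
Lemma~\ref{Lem.Hurwitz} for $C=\{0,1,\infty\}$.
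\end{proof}

\begin{claim}
\label{Claim.Bounded}
We have $|h|_r\leq1$ for all $r\in S$.
\end{claim}

\begin{proof}
The set $W=\{r\in S\mid|h|_r>1\}$ is open in $S$. It is also closed. Indeed,
near a point of $S\setminus W$, at least two of the $h_\ell$ have absolute
value $\leq1$, by~\eqref{Eq.Three} and Claim~\ref{Claim.Constant}. Two distinct
elements of $\Lambda$ have determinant $\pm1$ or $\pm2$,
so~\eqref{Eq.Linear} gives $|h|\leq1$ near this point. As $S$ is connected, it
remains to exclude the case $W=S$.

Assume that $W=S$. For $r\in S$, let $\rho_r$ be the reduction of the point
$(h_1:h_2)\in\PP^1(F_r)$. We show that $\rho_r\in\PP^1(\kappa)$. Otherwise $r$
is non-generic and $\rho_r$ is a non-constant rational function of $\tau$.
Choose $i\in\{1,2\}$ with $|h_i|_r=|h|_r$, and let $H\in\kappa(\tau)^2$ be the
residue of $h/h_i$. For $\ell\in\Lambda$ we have $\ell(H)\neq0$, and
by~\eqref{Eq.Linear} this is the residue of $h_\ell/h_i$. Take three elements
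of $\Lambda$ for which $r$ is regular. As linear forms, they vanish at three
distinct points of $\PP^1(\kappa)$. For any two of them, $\ell(H)/\ell'(H)$ is
a power of $\tau$ times a cube, by~\ref{S4} and
Lemma~\ref{Lem.Norm}\eqref{Lem.Norm2}. So, away from $\tau=0,\infty$, all
multiplicities of $\rho_r$ over these three points are divisible by $3$. This
contradicts Lemma~\ref{Lem.Hurwitz}.

The condition $\rho_r=(\bar c:1)$ means that $|h_1-ch_2|_r<|h_2|_r$, and
$\rho_r=(1:0)$ means that $|h_2|_r<|h_1|_r$. Hence $r\mapsto\rho_r$ is locally
constant on $S$, and thus constant. By~\ref{S2} we have
$\sigma_1h=(-h_1,h_2)$ and $\pi h=(h_2,h_1)$. So by~\ref{A2}, the constant
value is fixed by both $\rho\mapsto-\rho$ and $\rho\mapsto1/\rho$. There is no
such point in $\PP^1(\kappa)$.
\end{proof}

We now restrict to the line $r=(t,\sqrt2)$, $t\in\RR$, which lies in $S$. The
set $J\subseteq\RR$ of those $t$ for which $r$ is generic is dense and stable
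under $t\mapsto t+1$. Using~\ref{A4}, choose continuous lifts
$T_i,T_i'\colon\RR\to\RR$ of $\trop_{P_i}$, $\trop_{P_i'}$ along this line for
$i=1,2$, and put $T_+=T_1+T_2$ and $T_+'=T_1'+T_2'$. We have
$\trop_{P_1}=t+N\trop_{D_1}$, where $\trop_{D_1}$ is continuous and periodic,
and similarly for $P_1'$. Hence there are integers $m\equiv n\equiv1\pmod N$
with
\begin{equation}
\label{Eq.Winding}
 T_1(t+1)=T_1(t)+n\,,\qquad T_1'(t+1)=T_1'(t)+m\,,
\end{equation}
and $m=1$ if $D'=0$.

For $t\in J$ and $\ell\in\{1,2,+\}$, the element $h_\ell$ has a residue
$\bar h_\ell(t)\in\kappa$ at $(t,\sqrt2)$, by Claim~\ref{Claim.Bounded}
and~\eqref{Eq.Linear}. Define $\Phi_\ell\colon J\to\kappa$ by
\[
 \Phi_\ell(t)=\bar h_\ell(t)+2\bar a\fl{T_\ell'(t)}-2\fl{T_\ell(t)}\,.
\]
By~\ref{S3} and Lemma~\ref{Lem.Tate}\eqref{Lem.Tate2},
\begin{equation}
\label{Eq.Phi}
 \Phi_+-\Phi_1-\Phi_2=\bar a-1\qquad\text{on $J$.}
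\end{equation}

\begin{claim}
The function $\Phi_1$ is constant.
\end{claim}

\begin{proof}
Let $t_0\in\RR$ be arbitrary. If $(t_0,\sqrt2)$ is $\ell$-regular, then
$T_\ell(t_0)$ and $T'_\ell(t_0)$ are not integers, by~\eqref{Eq.Nonzero}.
Together with Claims~\ref{Claim.Constant} and~\ref{Claim.Bounded}, this shows
that $\Phi_\ell$ is constant on the points of $J$ near $t_0$.
By~\eqref{Eq.Three}, this applies to at least two of $\Phi_1$, $\Phi_2$,
$\Phi_+$, and by~\eqref{Eq.Phi} the conclusion then holds for all three. Since
$J$ is dense, $\Phi_1$ extends to a locally constant function on $\RR$.
\end{proof}

By~\ref{A1} we have $\bar h_1(t+1)=\bar h_1(t)$ for $t\in J$.
So~\eqref{Eq.Winding} yields $0=\Phi_1(t+1)-\Phi_1(t)=2(\bar am-n)$ in
$\kappa$, and the proposition follows.
\end{proof}

\section{Diophantine subsets of complex function fields}

In this section we prove Theorem~\ref{Thm.A}. Throughout, $K$ is a finitely
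generated extension of $\CC$ of transcendence degree $d\geq2$.

\begin{proposition}
\label{Prop.Z}
The subset $\ZZ$ of $K$ is Diophantine.
\end{proposition}

\begin{proof}
We first recall why $\CC$ is Diophantine in $K$. Choose a complex elliptic
curve that is not isogenous to a factor of the Albanese variety of a smooth
projective model of $K$. All its $K$-points are constant, so their
$x$-coordinates form the set $\CC$.

Write $K=\CC(t_1,\dots,t_d)[T]/(p)$ with a monic polynomial
$p\in\CC[t_1,\dots,t_d][T]$. After adding constants to $t_1$ and $t_2$, we may
assume that the discriminant of $p$ does not vanish identically on
$t_1=t_2=0$. Let $k_0\subseteq\CC$ be the field generated by the coefficients
of $p$, and choose $\varepsilon_1,\varepsilon_2\in\CC$ algebraically
independent over $k_0$. For $\varepsilon\in\{\varepsilon_1,\varepsilon_2\}$,
consider the system of Definition~\ref{Def.System} with $k=\CC$ and $N=3$, and
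make $K$ into a $K_0$-algebra by $s_i\mapsto t_i/\varepsilon$. The set
\[
 \Sigma_\varepsilon=\{a\in\CC\mid\cZ^0_a(K)\neq\varnothing\}
\]
is Diophantine in $K$. It is enough to show that
$\Sigma_{\varepsilon_1}\cap\Sigma_{\varepsilon_2}=1+3\ZZ$. The inclusion
``$\supseteq$'' follows from Proposition~\ref{Prop.Existence}.

Let $a\in\Sigma_{\varepsilon_1}\cap\Sigma_{\varepsilon_2}$. At least one
$\varepsilon\in\{\varepsilon_1,\varepsilon_2\}$ is transcendental over
$k_0(a)$. Choose a field $k_0(a)\subseteq k_1\subseteq\CC$ such that
$\{\varepsilon\}$ is a transcendence basis of $\CC$ over $k_1$. Let $\kappa$ be
an algebraic closure of $k_1(t_3,\dots,t_d)$, and let $\Omega$ be the completed
algebraic closure of $\kappa(\!(\varepsilon)\!)$. The inclusion
$k_1(\varepsilon)\subseteq\Omega$ extends to a Tate embedding
$\CC\subseteq\Omega$, and $t_3,\dots,t_d\in\Omega$ are algebraically
independent over $\CC$. Hence $t_1\mapsto\varepsilon s_1$,
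$t_2\mapsto\varepsilon s_2$ defines a homomorphism of $K_0$-algebras
\[
 \CC(t_1,\dots,t_d)\longrightarrow\Omega(s_1,s_2)\subseteq\cA^G\,.
\]
By Hensel's lemma, $p$ has a root in $\kappa[\![t_1,t_2]\!]$. This series
converges in $\cA^G$, since $\|\varepsilon s_i\|<1$ by~\ref{A3} and the
valuation is trivial on $\kappa$. So the homomorphism extends to $K$, and we
get $\cZ_a^0(\cA^G)\neq\varnothing$. By Proposition~\ref{Prop.Key}, there is
$n\in1+3\ZZ$ with $|a-n|<1$. As $a-n\in\kappa$, we conclude that $a=n$.
\end{proof}

\begin{corollary}
\label{Cor.Listable}
A subset of $\QQ^r$ is Diophantine in $K$ if and only if it is listable.
\end{corollary}

\begin{proof}
Listable subsets of $\ZZ^{r+1}$ are Diophantine over $\ZZ$ by~\cite{Ma70}, and
hence in $K$ by Proposition~\ref{Prop.Z}. Writing the elements of $\QQ^r$ with
a common denominator, we get one implication.

Conversely, let $\Sigma\subseteq\QQ^r$ be Diophantine in $K$. With the notation
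of the previous proof, the coefficients of its equations lie in
$K'=k'(t_1,\dots,t_d)[T]/(p)$, where $k'\subseteq\CC$ is the algebraic closure
of a finitely generated field. Consider a solution in $K$ over a point of
$\Sigma$. It involves finitely many complex coefficients. By the
Nullstellensatz, they can be specialized to $k'$ in such a way that the
equations still hold and no denominator vanishes. So $\Sigma$ can be listed by
searching for solutions in the computable field $K'$.
\end{proof}

\section{Rationality of the fibres over rational points}

The goal of this section is to prove Theorem~\ref{Thm.B}. We first replace our
system by a system of quadratic forms, see Proposition~\ref{Prop.Quadrics}. We
then construct a family of varieties whose rationality is governed by the
common zeros of these forms, see Propositions~\ref{Prop.Rational}
and~\ref{Prop.Irrational}.

\medskip

From now on, $k=\QQ$, $\varepsilon=7$ and $N=21$, and we use the Tate embedding
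$\QQ\subseteq\Qbar\subseteq\Omega=\CC_7$. Let $\Pi\subseteq\QQ$ be the set of
all fractions $n/m$ with $m\equiv n\equiv1\pmod{21}$.

\begin{proposition}
\label{Prop.Quadrics}
There exist a finite set $\Theta\subseteq\QQ$, an integer $a_0$, a
$\QQ$-vector space $V$ of finite dimension $\geq4$, and quadratic forms
$Q_1,\dots,Q_e$ on $V$ with coefficients in $\QQ[a,s_1,s_2]$ such that:
\begin{enumerate}
\item\label{Q1} Each $Q_j$ has discriminant in $\QQ^\ast$ and vanishes at a
non-zero vector of $V$.
\item\label{Q2} For $a\in\Pi\setminus\Theta$, the $Q_j$ have a non-trivial
common zero over $\CC(s_1,s_2)$.
\item\label{Q3} For $a=a_0$ and all $d\geq1$, the $Q_j$ have no non-trivial
common zero over
\[
 K_d=\Qbar\Bigl(s_1,s_2,\sqrt{1+7s_1^d+7s_2^d}\Bigr)\,.
\]
\end{enumerate}
\end{proposition}

For the proof we need to control the points at infinity of a compactification.

\begin{lemma}
\label{Lem.Open}
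Let $K\subseteq\cA^G$ be a subfield, let $W$ be a smooth $K$-scheme of finite
type, and let $W^\circ\subseteq W$ be open and dense. If
$W(K)\neq\varnothing$, then $W^\circ(\cA^G)\neq\varnothing$.
\end{lemma}

\begin{proof}
Let $p\in W(K)$. We may assume that $p\notin W^\circ$. Take \'etale coordinates
centred at $p$ and the preimage of a general line through the origin. After
shrinking, this is a curve $C\subseteq W$ with
$C\setminus\{p\}\subseteq W^\circ$, together with an \'etale function $\lambda$
on $C$ that vanishes only at $p$. Shrinking further, we may write
$C=\Spec K[\lambda,T]_g/(\varphi)$, where $p=(0,0)$ and where
$c=\partial_T\varphi(0,0)$ and $g(0,0)$ are non-zero, hence units of $\cA^G$.
Fix a small closed ball around $0$ in $\cA^G$. For sufficiently small
$\lambda\in\Omega^\ast$, the map $T\mapsto T-c^{-1}\varphi(\lambda,T)$ is a
contraction of this ball. Its fixed point $T$ satisfies $\varphi(\lambda,T)=0$,
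and $g(\lambda,T)$ is a unit, being close to $g(0,0)$. Since $\lambda$ is a
unit as well, we get an $\cA^G$-point of $C\setminus\{p\}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop.Quadrics}]
Decompose the generic fibre of $\cZ\to\AA^1_{K_0}$ into smooth affine locally
closed subschemes, choose a smooth projective compactification of each of them,
and take the disjoint union. After a Veronese embedding, this union is cut out
by quadrics. Spreading out, we get over a dense open subset of $\AA^1_{K_0}$:
\begin{itemize}
\item a smooth projective family $W$, cut out by quadratic forms $q_j(\xi)$ in
at least two variables, with coefficients in $\QQ[a,s_1,s_2]$;
\item a fibrewise dense open subset $W^\circ\subseteq W$ and a surjective
morphism $W^\circ\to\cZ$ that is a disjoint union of immersions.
\end{itemize}
Let $\Theta$ be the set of rational numbers outside this open subset. For
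$a\in\Pi\setminus\Theta$, the fibre $W_a$ has a point over $\CC(s_1,s_2)$, by
Proposition~\ref{Prop.Existence}.

Choose an integer $a_0\notin\Theta$ with $a_0\not\equiv1\pmod7$. By
Proposition~\ref{Prop.Key}, $\cZ_{a_0}(\cA^G)$ is empty. By~\ref{A3}, the
binomial series for the square root of $1+7s_1^d+7s_2^d$ converges in $\cA^G$,
so $K_d$ embeds into $\cA^G$ over $K_0$. Lemma~\ref{Lem.Open} now shows that
$W_{a_0}(K_d)$ is empty.

Finally, introduce a second set of variables $\eta$, put
$\xi\cdot\eta=\sum_i\xi_i\eta_i$, and let $Q_1,\dots,Q_e$ be the forms
\[
 \xi\cdot\eta\,,\qquad\xi\cdot\eta+\eta_i^2\,,\qquad\xi\cdot\eta+q_j(\xi)\,.
\]
They satisfy~\eqref{Q1}. Their common zeros are the vectors $(\xi,0)$ with
$q_j(\xi)=0$ for all $j$, so~\eqref{Q2} and~\eqref{Q3} hold as well.
\end{proof}

Let $d=2e+6$. On $\AA^{e+3}$, with coordinates $s_1,s_2,t_1,\dots,t_e,v$,
consider
\[
 f=v^2-1-7s_1^d-7s_2^d-t_1^d-\dots-t_e^d\,.
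\]
The hypersurface $B=\{f=0\}$ is birational to a double cover of $\PP^{e+2}$
branched along a smooth hypersurface of degree $2e+6$. This cover has trivial
canonical class, so $B$ is not uniruled.

Let $a\neq a_0$ be an element of a field of characteristic zero. Over this
field, we define a closed subscheme of $\AA^{e+3}\times\PP(V^e)$ by
\begin{equation}
\label{Eq.X}
 (a-a_0)\,Q_j(\xi_j)+f\sum_{i=1}^et_i\,Q_j(\xi_i)=0\qquad(j=1,\dots,e)\,,
\end{equation}
where $\xi_1,\dots,\xi_e$ now denote vectors in $V$. Its fibre over a point of
$B$ is the projectivization of a product of $e$ non-degenerate quadric cones,
and so it is a geometrically integral complete intersection. Hence the
projection to $\AA^{e+3}$ is flat over a neighbourhood of $B$, and its generic
fibre is geometrically integral by~\cite[12.2.4]{EGA}. We denote by $X_a$ the
closure of this generic fibre.

\begin{proposition}
\label{Prop.Rational}
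If $a\in\Pi\setminus\Theta$ and $a\neq a_0$, then $X_a$ is rational over $\CC$.
\end{proposition}

\begin{proof}
We use the classical projection of an intersection of $e$ quadrics from a
linear space of dimension $e-1$ on it. Let $z$ be a non-trivial common zero of
the $Q_j$ over $\CC(s_1,s_2)$, and let $V'$ be a complement to the line spanned
by $z$. Write $\xi_i=\lambda_iz+\xi_i'$ with $\xi_i'\in V'$. Then
\[
 Q_j(\xi_i)=\lambda_i\langle z,\xi_i'\rangle_j+Q_j(\xi_i')\,,
\]
where $\langle\cdot,\cdot\rangle_j$ is the polar form of $Q_j$.
So~\eqref{Eq.X} is a system of $e$ linear equations for
$\lambda_1,\dots,\lambda_e$. Modulo $f$, its determinant equals
$(a-a_0)^e\prod_j\langle z,\xi_j'\rangle_j$, which is non-zero since the $Q_j$
are non-degenerate. Thus the generic fibre of $X_a\to\AA^{e+3}$ projects
birationally onto $\PP((V')^e)$.
\end{proof}

\begin{proposition}
\label{Prop.Irrational}
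If $a\in\CC$ is transcendental, then $X_a$ is not stably rational.
\end{proposition}

We follow~\cite{CP16} in using the specialization of $R$-equivalence as an
obstruction. Two rational points of a proper scheme over a field $F$ are
\emph{$R$-equivalent} if they can be joined by a chain of morphisms from
$\PP^1_F$ that are linked at $F$-points. We need two standard facts.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} On a stably rational projective variety over a field of
characteristic zero, any two smooth rational points are $R$-equivalent. This
follows by resolution of singularities from the birational invariance of the
set of $R$-equivalence classes for smooth projective
varieties~\cite[Proposition~10]{CS77}.
\item\label{R2} For a proper scheme over a discrete valuation ring,
$R$-equivalent points of the generic fibre have $R$-equivalent reductions,
see~\cite{Ko04}. Indeed, a rational map from the projective line over the ring
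is resolved by blowing up closed points, and after each blow-up all rational
points of the special fibre are still $R$-equivalent.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{Prop.Irrational}]
Assume that $X_a$ is stably rational over $\CC$. Then it is stably rational
over the algebraic closure of $\QQ(a)$, and hence over $\Qbar(\!(\varpi)\!)$
for some root $\varpi$ of $\delta=a-a_0$. Let $M=\Qbar(B)$, let
$\theta\in B(M)$ be the generic point, and let $F=M(\!(\varpi)\!)$.

Consider the graph of the morphism
$(\gamma_0:\gamma_1)=(f:\delta)\colon X_{a,F}\to\PP^1_F$, and let $\cX$ be its
closure in $\PP^{e+3}\times\PP(V^e)\times\PP^1$ over $M[\![\varpi]\!]$. On the
special fibre $\cX_0$ we have $\gamma_1\tilde f=0$, where $\tilde f$ is the
homogenization of $f$. On the part of $\cX_0$ over $\AA^{e+3}$ we also have
\begin{equation}
\label{Eq.Special}
 \gamma_1Q_j(\xi_j)+\gamma_0\sum_{i=1}^et_iQ_j(\xi_i)=0\qquad(j=1,\dots,e)\,,
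\end{equation}
where the $Q_j$ are taken at $a=a_0$. Let $\Sigma\subseteq\cX_0(M)$ be the set
of points whose image in $\PP^{e+3}(M)$ is $\theta$.

\setcounter{claim}{0}
\begin{claim}
\label{Claim.Springer}
The coordinate $\gamma_1$ does not vanish at any point of $\Sigma$.
\end{claim}

\begin{proof}
Otherwise, by~\eqref{Eq.Special}, the equations $\sum_it_iQ_j(\xi_i)=0$ have a
non-trivial solution over $M$. We argue as in Springer's theorem on quadratic
forms over valued fields. The field $M$ embeds into
$K_d(\!(t_1)\!)\cdots(\!(t_e)\!)$. So it has a valuation with residue field
$K_d$ whose value group is freely generated by the values of $t_1,\dots,t_e$.
For each $\xi_i\neq0$, choose a coordinate $c_i$ of minimal value. The values
of the $t_ic_i^2$ are distinct modulo $2$, so their minimum is attained for a
single index $i$. Dividing the equations by $t_ic_i^2$, we see that the residue
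of $\xi_i/c_i$ is a non-trivial common zero of the $Q_j$ over $K_d$. This
contradicts Proposition~\ref{Prop.Quadrics}\eqref{Q3}.
\end{proof}

\begin{claim}
\label{Claim.Closed}
The set $\Sigma$ is a union of $R$-equivalence classes.
\end{claim}

\begin{proof}
Let $\varphi\colon\PP^1_M\to\cX_0$ send an $M$-point into $\Sigma$. By
Claim~\ref{Claim.Springer}, $\gamma_1$ is not identically zero along $\varphi$,
and hence $\tilde f$ is. So the projection of $\varphi$ to $\PP^{e+3}$ is a
morphism to the closure of $B$ that passes through the generic point $\theta$.
It is constant, since $B$ is not uniruled.
\end{proof}

Let $p$ be the $F$-point of~\eqref{Eq.X} over $\theta$ for which each $\xi_j$
is a non-zero vector of $V$ with $Q_j(\xi_j)=0$, see
Proposition~\ref{Prop.Quadrics}\eqref{Q1}. The projection to $\AA^{e+3}$ is
smooth at $p$, so $p$ is a smooth point of $X_a$. Its reduction lies in
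$\Sigma$. On the other hand, being stably rational over $\Qbar(\!(\varpi)\!)$,
the variety $X_a$ has a smooth point $p'$ over this field. The reduction of
$p'$ lies over a point of $\PP^{e+3}(\Qbar)$, and thus it is not in $\Sigma$.
By~\ref{R1} and~\ref{R2}, the two reductions are $R$-equivalent. This
contradicts Claim~\ref{Claim.Closed}.
\end{proof}

\begin{corollary}
\label{Cor.Family}
There is a family $\cY\to U$ with the properties stated in
Theorem~\ref{Thm.B}.
\end{corollary}

\begin{proof}
Put $a(b)=1+21/(b^2+1)$. Choose a smooth projective model of $X_{a(b)}$ over
$\QQ(b)$ and spread it out to a smooth projective morphism $\cY\to U$. After
shrinking $U$, for every $b\in U(\CC)$ the number $a(b)$ is defined and lies
outside $\Theta\cup\{a_0\}$, and $\cY_b$ is integral and birational to
$X_{a(b)}$. If $b$ is transcendental, then so is $a(b)$, and we apply
Proposition~\ref{Prop.Irrational}.

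Let $b=i/j$ with coprime integers $i,j$. Then
$a(b)=(i^2+22j^2)/(i^2+j^2)$. The numerator and the denominator are congruent
modulo $21$. They are prime to $21$, since $-1$ is a square neither modulo $3$
nor modulo $7$. Multiplying both by a suitable integer, we see that
$a(b)\in\Pi$, and we apply Proposition~\ref{Prop.Rational}.
\end{proof}

\begin{thebibliography}{BDD23}

\bibitem[An96]{An96}
Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs},
Publ. Math. IH\'ES \textbf{83} (1996), 5--49.

\bibitem[BDD23]{BDD23}
K.~J.~Becher, N.~Daans, and P.~Dittmann, \emph{Uniform existential definitions
of valuations in function fields in one variable}, arXiv:2311.06044.

\bibitem[Be90]{Be90}
V.~G.~Berkovich, \emph{Spectral theory and analytic geometry over
non-Archimedean fields}, Math. Surveys Monogr., vol.~33, Amer. Math. Soc., 1990.

\bibitem[BBB16]{BBB16}
F.~Bogomolov, C.~B\"ohning, and H.-C.~Graf von Bothmer, \emph{Birationally
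isotrivial fiber spaces}, Eur. J. Math. \textbf{2} (2016), 45--54;
arXiv:1405.1389.

\bibitem[CP16]{CP16}
J.-L.~Colliot-Th\'el\`ene and A.~Pirutka, \emph{Hypersurfaces quartiques de
dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4)
\textbf{49} (2016), 371--397.

\bibitem[CS77]{CS77}
J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, \emph{La $R$-\'equivalence sur les
tores}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{10} (1977), 175--229.

\bibitem[De78]{De78}
J.~Denef, \emph{The Diophantine problem for polynomial rings and fields of
rational functions}, Trans. Amer. Math. Soc. \textbf{242} (1978), 391--399.

\bibitem[EGA]{EGA}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV,
troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[Ei04]{Ei04}
K.~Eisentr\"ager, \emph{Hilbert's tenth problem for function fields of
varieties over $\CC$}, Int. Math. Res. Not. (2004), no.~59, 3191--3205.

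\bibitem[HPT18]{HPT18}
B.~Hassett, A.~Pirutka, and Y.~Tschinkel, \emph{Stable rationality of quadric
surface bundles over surfaces}, Acta Math. \textbf{220} (2018), 341--365.

\bibitem[KR92]{KR92}
K.~H.~Kim and F.~W.~Roush, \emph{Diophantine undecidability of
$\CC(t_1,t_2)$}, J. Algebra \textbf{150} (1992), 35--44.

\bibitem[KR95]{KR95}
K.~H.~Kim and F.~W.~Roush, \emph{Diophantine unsolvability over $p$-adic
function fields}, J. Algebra \textbf{176} (1995), 83--110.

\bibitem[Ko04]{Ko04}
J.~Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci.
\textbf{40} (2004), 689--708.

\bibitem[KT19]{KT19}
M.~Kontsevich and Y.~Tschinkel, \emph{Specialization of birational types},
Invent. Math. \textbf{217} (2019), 415--432.

\bibitem[Ma70]{Ma70}
Yu.~V.~Matiyasevich, \emph{The Diophantineness of enumerable sets},
Dokl. Akad. Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem[MB05]{MB05}
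L.~Moret-Bailly, \emph{Elliptic curves and Hilbert's tenth problem for
algebraic function fields over real and $p$-adic fields}, J. Reine Angew. Math.
\textbf{587} (2005), 77--143.

\bibitem[NS19]{NS19}
J.~Nicaise and E.~Shinder, \emph{The motivic nearby fiber and degeneration of
stable rationality}, Invent. Math. \textbf{217} (2019), 377--413.

\bibitem[Po02]{Po02}
F.~Pop, \emph{Elementary equivalence versus isomorphism}, Invent. Math.
\textbf{150} (2002), 385--408.

\bibitem[Ta95]{Ta95}
J.~Tate, \emph{A review of non-Archimedean elliptic functions}, Elliptic
curves, modular forms, \& Fermat's last theorem (Hong Kong, 1993),
Int. Press, 1995, pp.~162--184.

\end{thebibliography}

\end{document}
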